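\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Hap}{H_{\mathcal{F}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{A Covering Argument for Approximate Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kazhdan and Ziegler proved that if a map from a vector space over $\F_p$ to the forms of degree $d<p-1$ is additive up to errors of bounded rank, then it is within bounded rank of a linear map. They interpreted this as the computation of a first approximate cohomology group and asked for a description of the higher groups. We answer their question. For every abelian group, every finite field of characteristic greater than $d$ and every $n$, each approximate $n$-cocycle is within bounded rank of a cocycle. Moreover, the $n$th approximate cohomology group is the quotient of the ordinary one by the sums of cup products of classes with coefficients in forms of lower degree. The main ingredient is a covering theorem for cocycles of all degrees, which resembles the linear maps covering lemma from the bilinear Bogolyubov argument.
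\end{abstract}

\section{Introduction}

Let $\F$ be a finite field of characteristic $p$ and let $P_d$ be the space of forms of degree $d$ over $\F$ in the variables $x_1,x_2,\dots$. For $d\ge2$, the \emph{rank} of an element of $P_d$ is the least $r$ for which it is a sum of $r$ products of two forms of positive degree. Our starting point is the following result of Kazhdan and Ziegler~\cite{KZ}.

\begin{theorem}[Kazhdan--Ziegler]\label{kz}
Let $\F=\F_p$ with $p>d+1$ and let $V$ be a vector space over $\F$ of countable dimension. If $f\colon V\to P_d$ is a map for which the forms $f(u+v)-f(u)-f(v)$ have bounded rank, then there is a linear map $L\colon V\to P_d$ for which the forms $f(v)-L(v)$ have bounded rank. The map $L$ is unique up to finite sums of maps $v\mapsto Q(v)S$, where $Q\colon V\to P_a$ is linear, $S\in P_{d-a}$ and $0<a<d$.
\end{theorem}

They placed this theorem in a general framework. Let a group $G$ act trivially on $P_d$, and call a cochain $f\colon G^n\to P_d$ \emph{bounded} if its values have bounded rank. It is an \emph{approximate cocycle} if $\partial f$ is bounded, and an \emph{approximate coboundary} if $f-\partial h$ is bounded for some cochain $h$. The \emph{approximate cohomology group} $\Hap^n(G,P_d)$ is the quotient of the former by the latter. There is a natural map
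\[a^n\colon H^n(G,P_d)\to \Hap^n(G,P_d),\]
and Theorem~\ref{kz} says that $a^1$ is surjective for $G=V$ and identifies its kernel. Kazhdan and Ziegler asked for a description of $\Hap^n(V,P_d)$ for $n>1$~\cite[Question 1.9]{KZ}.\footnote{We use the numbering of the arXiv version. In~\cite{KZ} the rank is computed over the algebraic closure of $\F$. This gives the same bounded cochains, since for $p>d$ the rank over $\F$ is bounded in terms of $\F$, $d$ and the rank over the algebraic closure~\cite{LZ}.}

The later work that we know of concerns $n=1$. The papers~\cite{DESTV,STV} treat special cases of the analogous problem for maps from $\mathbb Z$ to matrices. The inverse theorem for the Gowers norms, on which the proof of Theorem~\ref{kz} rests, is now known with quasipolynomial bounds in high characteristic~\cite{MilUk}. We are not aware of any previous result for $n\ge2$, even when $d=2$.

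In this paper we answer the question for all $n$, and for all abelian groups. Multiplication of polynomials gives cup products, and we define the space of \emph{classes of finite rank} by
\[H^n_f(G,P_d)=\sum_{0<a<d}\ \sum_{i=0}^n H^i(G,P_a)\cdot H^{n-i}(G,P_{d-a})\ \subseteq\ H^n(G,P_d).\]

\begin{theorem}[Approximate cohomology of abelian groups]\label{main}
Let $G$ be an abelian group and let $\F$ be a finite field of characteristic $p>d\ge2$. Then for every $n\geq 0$ the map $a^n$ induces an isomorphism
\[\Hap^n(G,P_d)\cong H^n(G,P_d)/H^n_f(G,P_d).\]
In particular, every approximate cocycle is the sum of a cocycle and a bounded cochain.
\end{theorem}

In the setting of Theorem~\ref{kz} this is quite explicit. We have
\[H^n(V,P_d)=\bigoplus_{i+2j=n}\Hom(\Lambda^iV\otimes\Gamma^jV,\,P_d),\]
where $\Gamma^j$ is the divided power, and the cup product is dual to the usual coproduct. For instance, $\Hap^2(V,P_d)$ is the direct sum of $\Hap^1(V,P_d)$ and the space of alternating bilinear maps $V\times V\to P_d$, taken modulo finite sums of the maps
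\[\beta(u,v)S\qquad\text{and}\qquad Q(u)Q'(v)-Q(v)Q'(u).\]
Here $\beta$ is alternating and bilinear, $Q$ and $Q'$ are linear, and all factors are forms of positive degree.

\head{Remark on the characteristic.} Some assumption on $p$ is needed, since $a^1$ is not surjective when $p=d=2$, by an example of Tao quoted in~\cite[Remark 1.6]{KZ}. We actually prove a multigraded statement, Theorem~\ref{multi}. It also covers tensors with the partition rank, and in that case there is no restriction on $p$.

\head{Remark on bounds.} Like the question that it answers, Theorem~\ref{main} is qualitative. We do not bound the distance from $f$ to a cocycle in terms of the rank of $\partial f$.

\head{Earlier work and an outline of the proof.} We do not use the Gowers norms. Part of our proof resembles Mili\'cevi\'c's bilinear Bogolyubov argument in abelian groups~\cite{Mil}, whose vector space predecessors are~\cite{BL,GM,HL}. That argument deals with a family of sets $U_y$ of bounded size, indexed by a group. The linear maps covering lemma~\cite[Lemma 19 and Corollary 20]{Mil} shows that a bounded number of Freiman homomorphisms account for the intersections $(U_{y+z}-U_z)\cap(U_{y+w}-U_w)$, for many $y,z,w$. The homomorphisms are collected greedily, and then $z$ and $w$ are fixed by averaging. Later, in the algebraic regularity lemma~\cite[Theorem 4]{Mil}, relations are added to an increasing chain until typical points create no new ones.

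We prove a covering theorem with cocycles in place of homomorphisms. An \emph{invariant system} in a vector space $W$ assigns a subspace $\cU(I)\le W$ to each finite set $I\subseteq G$, in such a way that $\cU(I)\subseteq\cU(J)$ for $I\subseteq J$, $\cU(I+g)=\cU(I)$ for $g\in G$, and $\dim\cU(I)\le\Delta(|I|)$ for some non-decreasing function $\Delta$. For a sequence $t=(t_0,\dots,t_n)$, we write $\cU(t)$ for $\cU(\{t_0,\dots,t_n\})$ and $t^{(i)}$ for $t$ with $t_i$ deleted. From now on we use homogeneous cochains, so $\partial u(t)=\sum_i(-1)^iu(t^{(i)})$.

\begin{theorem}[Cocycles covering theorem]\label{cover}
Let $G$ be an abelian group, let $\cU$ be an invariant system in a vector space $W$ over a finite field and let $n\ge1$. Then there are translation-invariant cocycles $z_1,\dots,z_m\colon G^{n+1}\to W$, where $m\le\Delta(n+1)$, and an invariant system $\cU'$ with the following property. Every function $u\colon G^{n+1}\to W$ such that $\partial u=0$ and $u(t)\in\cU(t)$ for all $t$ can be written as
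\[u=\lambda_1z_1+\dots+\lambda_mz_m+\partial c,\]
where $\lambda_i\in\F$ and $c(t)\in\cU'(t)$ for all $t\in G^n$.
\end{theorem}

To see the analogy, take $n=1$ and subspaces $U_y$ of bounded dimension. The theorem then concerns the functions $v$ with $v(x+y)-v(x)\in U_y$ for all $x$ and $y$. It says that, modulo constants and a fixed finite-dimensional subspace, they are all linear combinations of a bounded number of homomorphisms.

The proof of Theorem~\ref{main} has three steps.
\begin{itemize}
\item[\textbf{Step 1.}] Show that a cocycle with values in an invariant system is determined, up to coboundaries from a larger system, by its value at one well-chosen sequence.
\item[\textbf{Step 2.}] Deduce Theorem~\ref{cover} and a K\"unneth formula for cochains of bounded tensor rank.
\item[\textbf{Step 3.}] Filter the bounded cochains by the number of factors, and apply the K\"unneth formula to the successive quotients.
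\end{itemize}

Several other ideas are borrowed. The cokernel in Lemma~\ref{onepoint} imitates the derivative of an FI-module~\cite{CE}. Passing from most sequences to all of them is self-correction in the style of Blum, Luby and Rubinfeld~\cite{BLR}; see Austin and Moore~\cite{AM} for higher cocycles. The two lemmas in Section~\ref{secFree} adapt arguments of Milnor and Moore~\cite{MM} and of Erman, Sam and Snowden~\cite{ESS}.

\head{Organization of the paper.} Section~\ref{secPrelim} fixes notation. Step 1 occupies Sections~\ref{secSys} and~\ref{secInv}. Section~\ref{secFree} contains two algebraic lemmas. Steps 2 and 3 are carried out in Sections~\ref{secKun} and~\ref{secMain}. We use standard facts about group cohomology freely; see~\cite{Brown}.

\section{Cochains and means}\label{secPrelim}

Throughout, $G$ is an abelian group and all vector spaces are over the finite field $\F$. The action of $G$ on a vector space is trivial unless stated otherwise.

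\head{Norms.} A \emph{normed space} is a vector space $M$ with a function $\|\cdot\|\colon M\to[0,\infty)$ such that $\|0\|=0$, $\|x+y\|\le\|x\|+\|y\|$ and $\|\lambda x\|\le\|x\|$ for $\lambda\in\F$. If no norm is specified on a finite-dimensional space, we use the zero norm.

Let $W$ be a vector space. The \emph{coefficients} of $x\in M\otimes W$ are the elements $(1\otimes\phi)x$ with $\phi\in W^*$. They form a subspace of $M$ of finite dimension $\rk x$, and we let $\|x\|$ be the largest norm of a coefficient. This is again a norm, and applying a linear map to the second factor does not increase it. We call a subset of $M\otimes W$ \emph{bounded} if both $\rk x$ and $\|x\|$ are bounded on it. For a function $u$ we put $\|u\|=\sup_t\|u(t)\|$.

\head{Cochains.} If $G$ acts linearly on $M$, let $C^n(M)$ be the space of functions $f\colon G^{n+1}\to M$ with $f(t+g)=g\cdot f(t)$. We write $H(M)$ for the cohomology of $C(M)$, and $H$ for the ring $H(\F)$. If $M$ is normed and the action preserves the norm, then $C_b(M)$ and $C_b(M\otimes W)$ denote the subcomplexes of cochains with bounded image, and $H_b$ denotes their cohomology.

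\head{Means.} A \emph{mean} on a set $Y$ is a finitely additive probability measure defined on all subsets of $Y$. As $G$ is abelian, it has a translation-invariant mean, and we fix one. We always give $Y^m$ the iterated mean $\E_{y_1}\E_{y_2}\cdots\E_{y_m}$. Fubini's theorem fails for means, so we never permute coordinates. We only use that passing to a subsequence of the coordinates preserves the measure, and that Markov's inequality may be applied to an initial segment of the coordinates. The iterated mean on $G^m$ is translation-invariant.

\section{Systems of vector spaces}\label{secSys}

In this section $Y$ is any set with a mean and $\Delta$ is a non-decreasing function with positive integer values. A \emph{$\Delta$-system} $\cE$ on $Y$ is a functor from the finite subsets of $Y$, ordered by inclusion, to vector spaces, such that $\dim\cE(I)\le\Delta(|I|)$. The maps $\cE(I)\to\cE(J)$ need not be injective, and we omit them from the notation. For a sequence $t$ of elements of $Y$ or of $Y^L$, let $\cE(t)$ be the value of $\cE$ on the set of all elements of $Y$ occurring in $t$.

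An \emph{$n$-cochain} on $Y^L$ with values in $M\otimes\cE$ assigns an element $u(t)\in M\otimes\cE(t)$ to each $t\in(Y^L)^{n+1}$. If $L'\le L$, we regard cochains on $Y^{L'}$ as cochains on $Y^L$ by projecting to the \emph{last} $L'$ coordinates. This commutes with $\partial$. For $t\in(Y^L)^{n+1}$, let $\bar t\in Y^{n+1}$ be the sequence of last coordinates. We say that an $n$-cochain $u$ on $Y$ is \emph{closed on} $(s,t)\in Y^{n+1}\times(Y^L)^{n+1}$ if $\partial u$ vanishes on every subsequence of $(s,\bar t\,)$ of length $n+2$.

The first lemma says that a cocycle which vanishes at one typical sequence agrees with a coboundary at most sequences.

\begin{lemma}\label{onepoint}
Let $n\ge0$ and $\varepsilon>0$. There is $L=L(n,\Delta,\varepsilon)$ such that for every $\Delta$-system $\cE$ on $Y$ there is a set $\Omega\subseteq Y^{n+1}\times(Y^L)^{n+1}$ of measure at least $1-\varepsilon$ with the following property. Let $M$ be a normed space, let $s\in Y^{n+1}$ and let $u$ be an $n$-cochain on $Y$ with values in $M\otimes\cE$ such that $u(s)=0$. Then there is an $(n-1)$-cochain $b$ on $Y^L$ with values in $M\otimes\cE$ such that $\|b\|\le O_n(\|u\|)$ and
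\[u(t)=\partial b(t)\quad\text{whenever $(s,t)\in\Omega$ and $u$ is closed on $(s,t)$.}\]
When $n=0$, we mean that $b=0$.
\end{lemma}

\begin{proof}
For $y\in Y$, let $N_y(t)$ be the kernel of $\cE(t)\to\cE(y,t)$. We use induction on $n$. We first find $L'$, a set $\Omega^\circ\subseteq Y^{n+1}\times(Y^{L'})^{n+1}$ of measure at least $1-\varepsilon/2$ and a cochain $b$ on $Y^{L'}$ which satisfy the lemma with the weaker conclusion
\begin{equation}\label{weak}
u(t)-\partial b(t)\in M\otimes N_{s_0}(t).
\end{equation}
If $n=0$, take $L'=1$, $\Omega^\circ=Y\times Y$ and $b=0$. Indeed, $\partial u(s_0,t_0)=0$ and $u(s_0)=0$ imply that $u(t_0)$ vanishes in $M\otimes\cE(s_0,t_0)$.

Let $n\ge1$ and write $s=(s_0,s')$. For each $s_0$, apply the inductive hypothesis, with $\varepsilon/(2n+2)$ in place of $\varepsilon$, to the system
\[\cE_{s_0}(I)=\operatorname{coker}\big(\cE(I)\to\cE(I\cup\{s_0\})\big),\]
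whose dimensions are at most $\Delta(|I|+1)$. We get $L'$, which does not depend on $s_0$, and a set $\Omega_{s_0}$. Let $\Omega^\circ$ consist of those $(s,t)$ for which $(s',t^{(i)})\in\Omega_{s_0}$ for all $0\le i\le n$. Its measure is at least $1-\varepsilon/2$.

Given $s$ and $u$, put $c(\tau)=u(s_0,\tau)$ for $\tau\in Y^n$. This is a cochain with values in $M\otimes\cE(\,\cdot\,\cup\{s_0\})$, and
\begin{equation}\label{cone}
u(x)-\partial c(x)=\partial u(s_0,x)\quad\text{in }M\otimes\cE(s_0,x),\qquad x\in Y^{n+1}.
\end{equation}
Let $\tilde c$ be the image of $c$ in $M\otimes\cE_{s_0}$. Then $\tilde c(s')=0$. By~\eqref{cone}, if $u$ is closed on $(s,t)$, then $\tilde c$ is closed on every $(s',t^{(i)})$. Let $\tilde b$ be the cochain which the inductive hypothesis provides for $\tilde c$, and use linear sections of the quotient maps to lift it to a cochain $b'$ with values in $M\otimes\cE(\,\cdot\,\cup\{s_0\})$. For each $\tau\in(Y^{L'})^n$, choose a linear map $\sigma_\tau\colon\cE(s_0,\tau)\to\cE(\tau)$ which is a right inverse of $\cE(\tau)\to\cE(s_0,\tau)$ on the image of that map. Define
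\[b(\tau)=\sigma_\tau\big(c(\tau)-\partial b'(\tau)\big).\]
Then $\|b\|\le\|u\|+n\|\tilde b\|\le O_n(\|u\|)$.

Suppose that $(s,t)\in\Omega^\circ$ and that $u$ is closed on $(s,t)$. Then $(c-\partial b')(t^{(i)})$ vanishes in the cokernel for each $i$, so it is the image of $b(t^{(i)})$. Hence $\partial b(t)$ maps to $\partial c(t)$ in $M\otimes\cE(s_0,t)$. So does $u(t)$, by~\eqref{cone}. This proves~\eqref{weak}.

It remains to remove the kernel. For $m\ge0$, let
\[e(m)=\E_{y_1,\dots,y_m}\ \E_{t\in(Y^{L'})^{n+1}}\dim\big(N_{y_1}(t)+\dots+N_{y_m}(t)\big).\]
The increment $e(m+1)-e(m)$ is the mean over $(y_0,y_1,\dots,y_m,t)$ of the dimension of $N_{y_0}(t)$ modulo $N_{y_1}(t)+\dots+N_{y_m}(t)$. The increments are therefore non-increasing, and their sum is at most $\Delta((n+1)L')$. Hence, for $m=\lceil2\Delta((n+1)L')/\varepsilon\rceil$, the inclusion
\begin{equation}\label{chain}
N_{y_0}(t)\subseteq N_{y_1}(t)+\dots+N_{y_m}(t)
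\end{equation}
fails on a set of measure at most $\varepsilon/2$.

Let $L=m+L'$. For $t\in(Y^L)^{n+1}$, let $t^\circ$ be its projection to $(Y^{L'})^{n+1}$ and let $y_1,\dots,y_m$ be the first $m$ coordinates of $t_0$. Let $\Omega$ be the set of $(s,t)$ such that $(s,t^\circ)\in\Omega^\circ$ and~\eqref{chain} holds for $(s_0,y_1,\dots,y_m,t^\circ)$. Both are subsequences of $(s,t)$, so $\Omega$ has measure at least $1-\varepsilon$. Every $N_{y_i}(t^\circ)$ with $i\geq 1$ maps to zero in $\cE(t)$. Thus, on $\Omega$, \eqref{weak} gives $u(t)=\partial b(t)$.
\end{proof}

By~\eqref{cone}, a cochain which is a cocycle at most sequences is close to a coboundary once we adjoin a suitable point to the system. That point depends on the cochain. We now show, by a greedy argument, that one bounded set of points serves all cochains. For $T\subseteq Y$, write $\cE^T(I)=\cE(I\cup T)$. A $(-1)$-cochain with values in $M\otimes\cE^T$ is an element of $M\otimes\cE(T)$, and its coboundary is the corresponding constant $0$-cochain.

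\begin{lemma}\label{greedy}
Let $n\ge0$ and $\eta>0$. There are $L$ and $N$, depending only on $n,\Delta,\eta$ and $\F$, such that for every $\Delta$-system $\cE$ on $Y$ there is a set $T\subseteq Y$ of size at most $N$ with the following property. Let $M$ be a normed space and let $u$ be an $n$-cochain on $Y$ with values in $M\otimes\cE$ such that $\partial u=0$ outside a set of measure at most $\eta$. Then there is an $(n-1)$-cochain $b$ on $Y^L$ with values in $M\otimes\cE^T$ such that $\|b\|\le O_{n,\Delta}(\|u\|)$ and $u=\partial b$ outside a set of measure at most $7\cdot4^{n+1}\eta$.
\end{lemma}

\begin{proof}
Take $L$ and $\Omega$ from Lemma~\ref{onepoint} with $\varepsilon=\eta$, and let $\beta=4^{n+1}\eta$. For a cochain $u$ as in the statement, let $B_u(s)$ be the set of $t$ such that $(s,t)\notin\Omega$ or $u$ is not closed on $(s,t)$. The mean over $s$ of the measure of $B_u(s)$ is at most $\big(1+\binom{2n+2}{n+2}\big)\eta\le\beta$. Call $s$ \emph{good} for $u$ if $B_u(s)$ has measure at most $2\beta$. The good sequences have measure at least $1/2$.

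Put $m=\Delta(n+1)$ and $N=2|\F|^{m^2}$. Let $\mathcal A$ be the set of all cochains as in the statement with $M=\F^m$. Call two of them \emph{close} if their difference agrees, outside a set of measure at most $4\beta$, with the coboundary of a cochain on $Y^L$ with values in $\F^m\otimes\cE$. Given more than $N$ members of $\mathcal A$, averaging provides a sequence $s$ which is good for more than $|\F|^{m^2}$ of them. Two of these take the same value at $s$, and they are close by Lemma~\ref{onepoint}. So a maximal family $u_1,\dots,u_r\in\mathcal A$ with no two members close has $r\le N$.

For each $i$, choose $y_i\in Y$ such that $\partial u_i(y_i,\cdot)$ vanishes outside a set of measure at most $2\eta$. Let $T=\{y_1,\dots,y_r\}$. As in~\eqref{cone}, $u_i$ equals the coboundary of $u_i(y_i,\cdot)$ outside that set. By maximality, every member of $\mathcal A$ agrees with a coboundary in $\F^m\otimes\cE^T$ outside a set of measure at most $4\beta+2\eta$.

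Now let $M$ and $u$ be arbitrary, and pick $s$ which is good for $u$. Let $M_0$ be the space of coefficients of $u(s)$. It has dimension at most $m$ and its elements have norm at most $\|u\|$. Choose linear maps $\pi\colon M\to\F^m$ and $\iota\colon\F^m\to M_0$ such that $\iota\pi$ is the identity on $M_0$. The cochain $u-\iota\pi u$ vanishes at $s$, has norm at most $2\|u\|$ and is closed wherever $u$ is. By Lemma~\ref{onepoint}, it equals $\partial b_1$ outside $B_u(s)$, where $\|b_1\|\le O_n(\|u\|)$. Also $\pi u\in\mathcal A$, so $\pi u=\partial b_2$ outside a set of measure at most $4\beta+2\eta$. Since $\|\iota b_2\|\le\|u\|$ and $6\beta+2\eta\le7\beta$, we may take $b=b_1+\iota b_2$.
\end{proof}

\section{Cohomology of invariant systems}\label{secInv}

Fix a vector space $W$. For an invariant system $\cU$ in $W$ and a normed space $M$, let $K^n(\cU;M)$ be the space of functions $u\colon G^{n+1}\to M\otimes W$ such that $u(t)\in M\otimes\cU(t)$ for all $t$ and $\|u\|<\infty$. These functions need not be translation-invariant. We put $K^{-1}=0$. The sum of two invariant systems is an invariant system, so $K(M)=\bigcup_\cU K(\cU;M)$ is a complex. We abbreviate $K(\F)$ to $K$.

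The invariance of the mean now allows us to remove all exceptional sets.

\begin{proposition}\label{exact}
Let $\cU$ be an invariant system and let $n\ge0$. There are $s\in G^{n+1}$ and an invariant system $\cU'\supseteq\cU$ such that, for every normed space $M$, every cocycle $u\in K^n(\cU;M)$ with $u(s)=0$ lies in $\partial K^{n-1}(\cU';M)$.
\end{proposition}

\begin{proof}
A $0$-cocycle is constant, so assume that $n\ge1$. Let $\eta_j=(7n4^n)^j\eta_0$, where $\eta_0>0$ is so small that $(n+1)\eta_n<1$.

Let $Y$ be a power of $G$. A \emph{mixed sequence of type $j$} is a sequence $(t,a)$ consisting of $j$ elements of $G$ followed by some elements of $Y$. Deleting a term gives another mixed sequence, so $\partial$ acts on functions of mixed sequences and $\partial^2=0$. We put $u(t,a)=u(t,\bar a)$, where $\bar a$ is the sequence of last coordinates in $G$. We still have $\partial u=0$.

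For $j=0,1,\dots,n$ we shall construct a power $Y$ of $G$, sets $S(t)\subseteq G$ for sequences $t$ of length at most $j$, and a function $b$ on mixed sequences of length $n$ which vanishes on types greater than $j$. They will have the following properties.
\begin{itemize}
\item[\textbf{(i)}] The sets $S(t)$ have bounded size and $S(t+g)=S(t)+g$. Neither they nor $Y$ depend on $M$ or $u$.
\item[\textbf{(ii)}] We have $b(t,a)\in M\otimes\cU^{S(t)}(a)$ and $\|b\|<\infty$.
\item[\textbf{(iii)}] Let $w=u-\partial b$. For \emph{every} $t\in G^j$, the set of $a\in Y^{n+1-j}$ with $w(t,a)\ne0$ has measure at most $\eta_j$.
\end{itemize}

For $j=0$, apply Lemma~\ref{onepoint} to $\cU$ with $\varepsilon=\eta_0/2$ and let $Y=G^L$. Choose $s$ such that $\{a:(s,a)\notin\Omega\}$ has measure at most $\eta_0$. As $u$ is closed everywhere, the lemma provides $b$, with $S(\emptyset)=\emptyset$.

Suppose that the construction has been done for some $j<n$. For $t\in G^{j+1}$, let $S_0(t)$ be the union of $\{t_0,\dots,t_j\}$ and the sets $S(t^{(i)})$. Then $\cU^{S_0(t)}$ defines a system on $Y$, with a bound on dimensions that does not depend on $t$. The function $v_t=w(t,\cdot)$ is an $(n-j-1)$-cochain with values in $M\otimes\cU^{S_0(t)}$. The identity $\partial w=0$ reads
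\[\partial v_t(a)=(-1)^j\sum_{i=0}^j(-1)^iw(t^{(i)},a).\]
By \textbf{(iii)}, $\partial v_t$ vanishes outside a set of measure at most $n\eta_j$.

Apply Lemma~\ref{greedy} to these systems, with $\eta=n\eta_j$. We get $L$, independent of $t$, and sets $T_t\subseteq Y$ of bounded size. Translation by $g$ preserves the mean on $Y$ and carries the system for $t$ to the system for $t+g$. We may therefore choose $T_t$ when $t_0=0$ and put $T_{t+g}=T_t+g$. Let $S(t)$ consist of $S_0(t)$ and all coordinates of the elements of $T_t$. The lemma gives cochains $b_t$ on $Y^L$ with values in $M\otimes\cU^{S(t)}$ and uniformly bounded norms, such that $v_t=\partial b_t$ outside a set of measure at most $\eta_{j+1}$. Replace $Y$ by $Y^L$ and define $b(t,a)=(-1)^{j+1}b_t(a)$ on sequences of type $j+1$. This changes $w(t,\cdot)$ to $v_t-\partial b_t$, so \textbf{(i)}--\textbf{(iii)} hold for $j+1$.

Finally, let $j=n$ and $t\in G^{n+1}$. Since $(n+1)\eta_n<1$, there is $a\in Y$ such that $w(t^{(i)},a)=0$ for all $i$. Then $\partial w(t,a)=0$ gives $w(t)=0$. Thus $u$ is the coboundary of the restriction of $b$ to $G^n$, and we may take $\cU'(I)=\cU\big(I\cup\bigcup_{t\in I^n}S(t)\big)$.
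\end{proof}

\begin{corollary}\label{finite}
\textbf{\textup{(i)}} For all $\cU$ and $n$, the image of $H^n(K(\cU;\F))$ in $H^n(K)$ is finite-dimensional.

\noindent\textbf{\textup{(ii)}} For every normed space $M$, the inclusion $M\otimes K\to K(M)$ induces an isomorphism in cohomology.
\end{corollary}

\begin{proof}
Part \textbf{(i)} holds because the cocycles vanishing at $s$ have codimension at most $\dim\cU(s)$.

For \textbf{(ii)}, let $u\in K^n(\cU;M)$ be a cocycle and let $\pi$ be a projection of $M$ onto the space of coefficients of $u(s)$. Then $\pi u$ is a cocycle in $M\otimes K$, and $u-\pi u$ is a coboundary by Proposition~\ref{exact}. This proves surjectivity. For injectivity, suppose that $u\in M_0\otimes K$, where $M_0\le M$ is finite-dimensional, and that $u=\partial c$ in $K(M)$. If $\pi$ is a projection onto $M_0$, then $u=\partial(\pi c)$ and $\pi c\in M_0\otimes K$.
\end{proof}

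\section{Two freeness lemmas}\label{secFree}

\head{Free modules.} Write $H_*=H_*(G,\F)$, so that $H^n(W)=\Hom(H_n,W)$ for every vector space $W$. Since $G$ is abelian, $H_*$ is a connected graded Hopf algebra. The cup product is dual to its coproduct $\alpha\mapsto\sum\alpha'\otimes\alpha''$. For $f\in H^n(W)$ and $\alpha\in H_m$, define $f^\alpha\in H^{n-m}(W)$ by $f^\alpha(\beta)=f(\alpha\beta)$. The coproduct is multiplicative, so
\begin{equation}\label{leibniz}
(f_1f_2)^\alpha=\sum\pm f_1^{\alpha'}f_2^{\alpha''},
\end{equation}
where the signs depend only on the degrees.

\begin{lemma}\label{hopf}
Let $N'\subseteq H(W)$ be a graded $H$-submodule which is preserved by all maps $f\mapsto f^\alpha$. Then $N=H(W)/N'$ is a free graded $H$-module. In particular, $H(W)$ is free.
\end{lemma}

\begin{proof}
Let $H^+$ be the ideal of elements of positive degree. Lift a homogeneous basis of $N/H^+N$ to homogeneous elements $y_l\in N$. These generate $N$, by induction on the degree. Suppose that $\sum_lc_ly_l=0$ is a non-trivial relation of degree $n$, with $c_l\in H$. Let $e$ be the largest degree of an element $y_l$ with $c_l\ne0$. Choose $\alpha\in H_{n-e}$ such that $c_l(\alpha)\ne0$ for some $y_l$ of degree $e$.

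By~\eqref{leibniz}, we have $\sum_l\sum\pm c_l^{\alpha'}y_l^{\alpha''}=0$, which is a relation of degree $e$. A term lies in $H^+N$ unless $y_l^{\alpha''}$ has degree $e$, which requires $\deg y_l=e$ and $\deg\alpha''=0$. Hence $\sum_{\deg y_l=e}\pm c_l(\alpha)y_l\in H^+N$, which is a contradiction.
\end{proof}

\head{Free algebras.} Fix $\bd=(d_1,\dots,d_q)$ with $1\le d_i<p$ for all $i$. A \emph{weight} is an element $\ba\in\mathbb Z_{\ge0}^q$, and its \emph{size} is $|\ba|=\sum_ia_i$. Weights are ordered coordinatewise, and $\bb<\ba$ means that $\bb\le\ba$ and $\bb\ne\ba$. We consider $\F$-algebras $B=\bigoplus_\ba B_\ba$ which are graded both by weight and by degree, and are graded-commutative with respect to the degree. Given a totally ordered family of bihomogeneous elements, a \emph{monomial} is a product of them in non-decreasing order in which no element of odd degree is repeated.

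\begin{lemma}\label{freealg}
Let $B$ be such an algebra. Suppose that we are given $B_0$-linear derivations of $B$, each of which preserves the degree and lowers the weight by a standard basis vector, and that no non-zero element of any $B_\ba$ with $0<\ba\le\bd$ is killed by all of them. Let $(y_l)$ be bihomogeneous elements of non-zero weight such that, for each $0<\ba\le\bd$, those of weight $\ba$ project to a $B_0$-basis of
\[B_\ba\Big/\sum_{0<\bb<\ba}B_\bb B_{\ba-\bb}.\]
Then for each $\ba\le\bd$ the monomials of weight $\ba$ in the $y_l$ form a $B_0$-basis of $B_\ba$.
\end{lemma}

\begin{proof}
In a product of weight at most $\bd$, each $y_l$ occurs fewer than $p$ times. When $p$ is odd, elements of odd degree have square zero. So the monomials span $B_\ba$, by induction on $|\ba|$.

We also prove independence by induction on $|\ba|$. A relation of weight $\ba$ cannot involve a generator of weight $\ba$, by the choice of the $y_l$. It is therefore an element $F$ of the free graded-commutative $B_0$-algebra $B'$ on the generators of weight less than $\ba$. Suppose that $F\ne0$. By induction, $B'_\bb=B_\bb$ for $\bb<\ba$. Hence each of the given derivations $\delta$ lifts to $B'$, and $\delta F=0$.

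Let $e$ be the largest size of the weight of a generator occurring in $F$, so that $e<|\ba|$. Call a generator \emph{top} or \emph{low} according as its weight has size $e$ or less than $e$. Write $F=F_m+F_{m-1}+\cdots$, where $F_i$ collects the terms with exactly $i$ top factors and $F_m\ne0$. Write $F_m=\sum_\mu f_\mu\mu$ and $F_{m-1}=\sum_\nu g_\nu\nu$, where $\mu,\nu$ are monomials in the top generators and $f_\mu,g_\nu$ are polynomials in the low ones.

If $y$ is top or low, then $\delta y$ involves only low generators. Looking at the terms of $\delta F$ with $m$ top factors, we get $\delta f_\mu=0$ for all $\delta$. As $f_\mu$ has weight less than $\ba$, this implies that $f_\mu\in B_0$. In particular, $|\ba|=me$.

Write the left partial derivative of $F_m$ with respect to a top generator $y_l$ as $\sum_\nu c_{l\nu}\nu$, where $c_{l\nu}\in B_0$. The terms of $\delta F$ with $m-1$ top factors give
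\[\delta\Big(\sum_ly_lc_{l\nu}+g_\nu\Big)=0\]
for all $\delta$ and $\nu$. The weight of the element in brackets has size $e$, so it is non-zero and less than $\ba$. That element is therefore zero in $B'$, and so all $c_{l\nu}$ vanish. Thus all partial derivatives of $F_m$ are zero. Since all exponents are less than $p$, we get $F_m=0$, which is a contradiction.
\end{proof}

\section{A K\"unneth formula for bounded cochains}\label{secKun}

\begin{theorem}\label{kunneth}
For every normed space $M$ and every vector space $W$, the cup product
\[H_b(M)\otimes_HH(W)\to H_b(M\otimes W)\]
is an isomorphism.
\end{theorem}

\begin{proof}
By Lemma~\ref{hopf}, there is a graded space of cocycles $Z=\bigoplus_jZ^j\subseteq C(W)$ such that $H\otimes Z\to H(W)$ is an isomorphism. In this proof we allow $G$ to act on $M$, preserving the norm. We must show that the cup product
\[\Phi_M\colon H_b(M)\otimes Z\to H_b(M\otimes W)\]
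is an isomorphism.

First suppose that $M$ is finite-dimensional, so that all cochains are bounded. The claim holds for $M=\F$ by the choice of $Z$. If $M$ is simple and non-trivial, then some $g-1$ is an automorphism of the module $M$. As $G$ is abelian, it induces zero on cohomology, so both sides vanish. By the five lemma, $\Phi_M$ is an isomorphism for every finite-dimensional $M$.

For general $M$, let $D^{i,j}$ be the space of functions $f\colon G^{i+1}\times G^{j+1}\to M\otimes W$ such that $f(x+g;t+g)=g\cdot f(x;t)$, $\|f\|<\infty$ and, for some invariant system $\cU$, we have $f(x;t)\in M\otimes\cU(t)$ for all $x$ and $t$. This is a double complex, with total differential $\partial_x+(-1)^i\partial_t$.

Every $f\in C_b^j(M\otimes W)$ takes values in $M\otimes\cU$ for some invariant system: let $\cU(I)$ be the smallest subspace such that $f(I^{j+1})\subseteq M\otimes\cU(I)$. So $C_b^j(M\otimes W)$ is the set of elements of $D^{0,j}$ that do not depend on $x$. The sequence
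\[0\to C^j_b(M\otimes W)\to D^{0,j}\to D^{1,j}\to\cdots\]
is exact, since inserting $t_0$ at the beginning of $x$ is a contracting homotopy. Hence the inclusion of $C_b(M\otimes W)$ in the total complex is an isomorphism in cohomology. The Alexander--Whitney chain map, which sends $f\in D^{i,j}$ to $f(t_0,\dots,t_i;t_i,\dots,t_{i+j})$, is a left inverse of this inclusion. It follows that $\Phi_M$ is the map in total cohomology induced by
\[\psi\colon C^i_b(M)\otimes Z^j\to D^{i,j},\qquad\psi(h\otimes z)(x;t)=h(x)\otimes z(t).\]

We compute the cohomology of the cone of $\psi$, first in the variable $t$. Let $M_i$ be the space of bounded functions $G^i\to M$, with the supremum norm. Setting $x_0=0$ identifies $C^i_b(M)$ with $M_i$ and $D^{i,\bullet}$ with $K(M_i)$. The map $\psi$ becomes the composition
\[M_i\otimes Z\to M_i\otimes K\to K(M_i).\]
For $j\ge-1$, let $X^j$ be the $j$th cohomology group of the cone of the inclusion $Z\to K$. The group $G$ acts on $X^j$ by translations. By Corollary~\ref{finite}\textbf{(ii)}, there is a spectral sequence with
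\[E_1^{i,j}=M_i\otimes X^j\]
which converges to the cohomology of the cone of $\psi$. Its first differential sends $\xi\in M\otimes X^j$ to the function $g\mapsto g\xi-\xi$. Thus $E_2^{0,j}=(M\otimes X^j)^G$. It suffices to show that all $X^j$ vanish.

Each $X^j$ is a union of finite-dimensional submodules. Indeed, the cone of $Z\to K$ is the directed union of the $G$-invariant cones of $Z_0\to K(\cU;\F)$, where $Z_0\le Z$ is a finite-dimensional graded subspace with values in $\cU$. The image of $H^j(K(\cU;\F))$ has finite codimension in the $j$th cohomology of such a cone, and its image in $X^j$ is finite-dimensional by Corollary~\ref{finite}\textbf{(i)}.

Suppose that $j$ is minimal with $X^j\ne0$. Let $M$ be the dual of a non-zero finite-dimensional submodule of $X^j$. By minimality, the $j$th cohomology of the cone of $\psi$ is $(M\otimes X^j)^G$, which is non-zero. But $\Phi_M$ is an isomorphism for finite-dimensional $M$, which is a contradiction.
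\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
Take $s$ and $\cU'$ from Proposition~\ref{exact}. Choose cocycles $u_1,\dots,u_m\in K^n(\cU;\F)$, with $m\le\dim\cU(s)$, whose values at $s$ span the values at $s$ of all such cocycles. We have just shown that $Z\to K$ is an isomorphism in cohomology, so $u_i=z_i+\partial c_i$ for some $z_i\in Z^n$ and $c_i\in K^{n-1}$. Enlarge $\cU'$ so that it contains the values of the $c_i$. For each $u$, some $u-\sum_i\lambda_iu_i$ vanishes at $s$, and Proposition~\ref{exact} applies to it.
\end{proof}

\head{Cosimplicial modules.} We need the K\"unneth formula for certain subquotients as well. With pointwise multiplication, $R=C(\F)$ is a cosimplicial commutative ring and each $C(W)$ is a cosimplicial $R$-module. We write $H^*(X)$ for the cohomology of a cosimplicial $R$-module $X$, and we take tensor products over $R$ level by level. The Alexander--Whitney formula gives a cup product
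\begin{equation}\label{cup}
H^*(X)\otimes_HH^*(Y)\to H^*(X\otimes_RY).
\end{equation}
It is natural, associative, graded-commutative and compatible with connecting maps. We call $(X,Y)$ a \emph{K\"unneth pair} if~\eqref{cup} is an isomorphism. This is a symmetric condition.

The ring $R^n$ is the ring of all functions $G^n\to\F$. Its maximal ideals correspond to the ultrafilters $\omega$ on $G^n$, and its localization at each of them is the field $\F$. In particular, $\otimes_R$ is exact. The localization of $C^n(W)$ is the ultrapower $W^\omega$. The natural map
\begin{equation}\label{tensors}
C(W_1)\otimes_R\dots\otimes_RC(W_j)\to C(W_1\otimes\dots\otimes W_j)
\end{equation}
is injective. Indeed, this may be checked after localizing, and finitely many independent elements of $W^\omega$ are independent at $\omega$-almost every point. The image of~\eqref{tensors} consists of the cochains of bounded tensor rank.

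Call a class of cosimplicial $R$-modules \emph{thick} if it is closed under isomorphisms and direct summands, and contains the third term of a short exact sequence whenever it contains the other two. Let $\cT_0$ be the class of modules on the left of~\eqref{tensors}, and let $\cT$ be the smallest thick class containing $\cT_0$. Since $\otimes_R$ is exact and $\cT_0$ is closed under it, so is $\cT$.

\begin{corollary}\label{thick}
If $X,Y\in\cT$ and $H^*(Y)$ is a free $H$-module, then $(X,Y)$ is a K\"unneth pair.
\end{corollary}

\begin{proof}
Whenever $H^*(Y)$ is free, the five lemma shows that the modules $X$ for which $(X,Y)$ is a K\"unneth pair form a thick class.

Let $Y=C(W)$. Then this class contains $\cT_0$. To see this, apply Theorem~\ref{kunneth} to $M=W_1\otimes\dots\otimes W_j$, normed by the tensor rank, and note that a subset of $M\otimes W$ is bounded exactly when it has bounded tensor rank. Hence the class contains $\cT$. Adding one factor at a time, we deduce that $(X,Y)$ is a K\"unneth pair for all $X\in\cT$ and $Y\in\cT_0$.

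Now let $Y$ be as in the statement. By symmetry, its class contains $\cT_0$, and therefore $\cT$.
\end{proof}

\section{Approximate cohomology}\label{secMain}

We prove the main result in a more general form. Let $P$ be the polynomial ring over $\F$ in $q$ countable sets of variables, and let $P_\ba$ be the space of polynomials which are homogeneous of degree $a_i$ in the $i$th set. For $|\bd|\ge2$, the \emph{rank} of an element of $P_\bd$ is the least $r$ for which it is a sum of $r$ products $fg$ with $f\in P_\ba$, $g\in P_{\bd-\ba}$ and $0<\ba<\bd$, where $\ba$ may vary. The groups $\Hap^n(G,P_\bd)$ are defined as in the introduction, and
\[H_f(P_\ba)=\sum_{0<\bb<\ba}H(P_\bb)\cdot H(P_{\ba-\bb}).\]
The case $q=1$ of the next theorem is Theorem~\ref{main}. When $\bd=(1,\dots,1)$, the space $P_\bd$ consists of tensors and the rank is the partition rank.

\begin{theorem}\label{multi}
Let $G$ be an abelian group and let $\F$ be a finite field of characteristic $p$. Suppose that $1\le d_i<p$ for all $i$ and that $|\bd|\ge2$. Then for every $n\geq 0$ the map $H^n(G,P_\bd)\to\Hap^n(G,P_\bd)$ is surjective, and its kernel is $H^n_f(P_\bd)$.
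\end{theorem}

\begin{proof}
Let $A=\bigoplus_\ba C(P_\ba)$, which is a cosimplicial commutative $R$-algebra under pointwise multiplication. Let $J=\bigoplus_{\ba>0}C(P_\ba)$ and $Q=J/J^2$. A cochain with values in $P_\bd$ has bounded rank exactly when it is a finite sum of pointwise products of cochains of smaller weight, that is, when it lies in $(J^2)_\bd$. Therefore
\[\Hap^n(G,P_\bd)=H^n(Q_\bd).\]

\head{Step 1.} We first describe the ordinary cohomology $B=\bigoplus_\ba H(P_\ba)$, for which $B_0=H$. By~\eqref{leibniz}, the submodule $H_f(P_\ba)$ is preserved by the maps $f\mapsto f^\alpha$. So $H(P_\ba)/H_f(P_\ba)$ is free, by Lemma~\ref{hopf}. For all $0<\ba\le\bd$, choose homogeneous classes $y_l\in H(P_\ba)$ which project to a basis of this quotient.

The partial derivatives of $P$ induce $H$-linear derivations of $B$. Since $d_i<p$, no non-zero element of $P_\ba$ with $0<\ba\le\bd$ is killed by all of them. The same then holds for $H^n(P_\ba)=\Hom(H_n,P_\ba)$. By Lemma~\ref{freealg}, for each $\ba\le\bd$, the monomials of weight $\ba$ in the $y_l$ form an $H$-basis of $H(P_\ba)$. Those with at least two factors form a basis of $H_f(P_\ba)$.

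\head{Step 2.} We claim that multiplication gives isomorphisms
\begin{equation}\label{graded}
\Sym^j_R(Q)_\ba\to(J^j/J^{j+1})_\ba\qquad\text{for all }\ba\le\bd\text{ and }j\ge1.
\end{equation}
It is enough to check this at each level after localizing at an ultrafilter $\omega$, which replaces $A$ by $\bigoplus_\ba P_\ba^\omega$. Every family of partial derivatives with respect to variables from the same set defines a derivation of this algebra. No non-zero element of weight $0<\ba\le\bd$ is killed by all these derivations. Lemma~\ref{freealg}, with $B_0=\F$ and all degrees zero, shows that the algebra agrees with a polynomial algebra in weights at most $\bd$. This proves~\eqref{graded}.

\head{Step 3.} We prove by induction on $|\ba|$ that for $0<\ba\le\bd$ the module $Q_\ba$ lies in $\cT$, and the map $H(P_\ba)\to H^*(Q_\ba)$ is surjective with kernel $H_f(P_\ba)$. The case $\ba=\bd$ is the theorem. By the inductive hypothesis, for $0<\bb<\ba$ the module $H^*(Q_\bb)$ is free on the images of the $y_l$ of weight $\bb$.

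Let $j\ge2$. By~\eqref{graded}, the module $(J^j/J^{j+1})_\ba$ is a finite direct sum of modules $\bigotimes_\bb\Sym_R^{m_\bb}(Q_\bb)$, where $0<\bb<\ba$, $\sum m_\bb=j$ and $\sum m_\bb\bb=\ba$. Each $m_\bb$ is less than $p$. By averaging over permutations, the multiplication map
\[\bigotimes_\bb Q_\bb^{\otimes m_\bb}\to\bigotimes_\bb\Sym_R^{m_\bb}(Q_\bb)\]
is a split surjection. Hence $(J^j/J^{j+1})_\ba\in\cT$. By Corollary~\ref{thick} and graded commutativity, its cohomology is spanned over $H$ by the monomials of weight $\ba$ with $j$ factors.

Each such monomial, being a cup product of $j$ classes in $H^*(J)$, defines a class in $H^*((J^j)_\ba)$. Since $(J^j)_\ba=0$ for $j>|\ba|$, we may use downward induction on $j$ and the exact sequences
\[H^*((J^{j+1})_\ba)\to H^*((J^j)_\ba)\to H^*((J^j/J^{j+1})_\ba).\]
We find that $(J^2)_\ba\in\cT$, and that $H^*((J^2)_\ba)$ is spanned over $H$ by the monomials of weight $\ba$ with at least two factors. By Step 1, the images of these monomials in $H(P_\ba)$ are independent and span $H_f(P_\ba)$. Thus the map $H^*((J^2)_\ba)\to H(P_\ba)$ is injective in every degree, and its image is $H_f(P_\ba)$.

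Finally, consider the exact sequence
\[0\to(J^2)_\ba\to C(P_\ba)\to Q_\ba\to0.\]
It shows that $Q_\ba\in\cT$. By the injectivity just proved, its connecting maps vanish. Therefore $H^*(Q_\ba)\cong H(P_\ba)/H_f(P_\ba)$, which completes the induction.
\end{proof}

\end{document}
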